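\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=3cm,bottom=3cm,left=2cm,right=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ST}{\overline{\operatorname{ST}}}
\newcommand{\Xan}{X^{\mathrm{an}}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\val}{\operatorname{val}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
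\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Good moduli spaces of admissible $A_r$-stable curves]{Good Moduli Spaces of Admissible\\ $A_r$-Stable Curves for Every $r$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the stack $\cU_{g,n}^r$ of admissible $A_r$-stable curves has a proper good moduli space for all $g$, $n$ and $r\geq 1$. This settles a conjecture of Gori, Modin and Pernice, who treated the case $r\leq 5$. The proof compares the limits of a smooth curve by placing them in a polyhedron, which is read off from the Berkovich analytification. We also find all triples $(g,n,r)$ for which $\cU_{g,n}^r$ is maximal among the open substacks of $\cM_{g,n}^r$ with a separated good moduli space. The known bound $r\leq 2g-5$ is unnecessary for $n>0$, and it is optimal for $n=0$ and $g\geq 5$.
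\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The stack $\cM_{g,n}^r$ of $A_r$-stable curves parametrizes pointed curves with ample log-dualizing sheaf whose singularities have the form $y^2=x^{h+1}$ with $h\leq r$. Gori, Modin and Pernice \cite{GMP1,GMP2,GMP3} have asked which of its open substacks have a separated good moduli space. By \cite[Theorem~A]{AHLH}, these are the ones that are $\Theta$-complete and $\textsf{S}$-complete.

In \cite{GMP2} they define the open substack $\cU_{g,n}^r$ of admissible curves. They prove that the embedding $\cU_{g,n}^r\subset\cM_{g,n}^r$ satisfies both valuative criteria, and that no larger open substack has a separated good moduli space if $g\geq2$ and $r\leq 2g-5$. In \cite{GMP3} they construct a proper good moduli space of $\cU_{g,n}^r$ for $r\leq5$, and they conjecture that a separated one exists for every $r$ \cite[Conjecture~1.1]{GMP3}. We prove this conjecture and determine the exact range of maximality. The ground field $\kappa$ is algebraically closed of characteristic $0$.

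\begin{maintheorem}
Let $2g-2+n>0$ and $r\geq1$.
\begin{enumerate}
\item The stack $\cU_{g,n}^r$ is $\Theta$-complete and $\textsf{S}$-complete, and it has a proper good moduli space.
\item It is strictly contained in an open substack of $\cM_{g,n}^r$ with a separated good moduli space if and only if $n=0$ and
\[
g=2,\ r\geq3,\qquad\text{or}\qquad g=3,\ r\geq4,\qquad\text{or}\qquad g\geq5,\ r\geq 2g-4 .
\]
\end{enumerate}
\end{maintheorem}

The new assertion in (1) is $\textsf{S}$-completeness for $r\geq6$. We take from \cite{GMP3} that $\cU_{g,n}^r$ is $\Theta$-complete and that a separated good moduli space, if there is one, is proper. The other conditional results of \cite[Theorem~C]{GMP3}, such as non-projectivity, now hold unconditionally.

The last family of exceptions in (2) comes from two curves of genus one meeting in a node and in an $A_{2g-5}$-singularity. These curves can be added to $\cU_g^r$ without losing the separated good moduli space.

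\subsection*{A polyhedron of models}
Let $X$ be a smooth curve over a valued field. The points of $\Xan$ that reduce to an $A_{b-1}$-singularity of a model form a double cover of an open disc with $b$ branch points. If the singularity is not separating, this region is cut out of $\Xan$ along at most two edges of the stable graph of $X$.

We show that the resulting sets of vertices are nested or disjoint, apart from one configuration that admissibility excludes. Admissibility also determines the model inside each maximal set. What remains is one radius for each maximal set, and the possible radii form a convex polyhedron. All the corresponding models come from a single torus orbit, so any two of them are joined by a family over $\ST_R$. The argument uses no induction on $r$.

\subsection*{Relation with previous works}
For $r\leq3$ the stacks $\cU_{g,n}^r$ occur in the Hassett--Keel program \cite{HH,AFSW}; see \cite[Remark~3.8]{GMP2}. The proof for $r\leq5$ in \cite{GMP3} is a recursion on $r$. We use three of its ideas: testing $\textsf{S}$-completeness generically, composing families over $\ST_R$, and removing a singularity by such a family \cite[Proposition~4.21, Corollary~4.33, Lemma~4.36]{GMP3}. We prove the forms that we need.

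The description of Gorenstein models by radii on a tropical curve is familiar in genus one \cite{RSW}, and related methods apply to hyperelliptic curves \cite{BB}. An approach of this kind to $\cM_{g,n}^r$ is proposed in \cite[Section~1.1]{GMP3}. Our nested double covers of discs are local versions of the cluster pictures of \cite{DDMM}.

The proof of maximality follows the method of \cite[Section~3]{GMP2}, where the lemmas for $n>0$ are already stated without a bound on $r$. The additional work concerns closed chains, complementary curves of small genus, and the construction of the larger stack.

\subsection*{Outline of the paper}
Section~\ref{sec:prelim} recalls admissibility and contains the general reductions. Section~\ref{sec:gms} constructs the polyhedron and proves part (1) of the Main Theorem. Section~\ref{sec:max} proves part (2).

\section{Admissible curves and their families}\label{sec:prelim}

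We write $\cM=\cM_{g,n}^r$ and $\cU=\cU_{g,n}^r$. A singularity $A_h$ is \emph{odd} if $h$ is odd. It is \emph{separating} if normalizing it disconnects the curve.

\subsection{Admissibility}

\begin{definition}
A \emph{piece} of size $b\geq3$ of an $A_r$-stable curve $C$ is an open subset without markings that is isomorphic to $\{y^2=f(x)\}\subset\bA^2$, with $f$ monic of degree $b$. It is \emph{small} if $b\leq r$, and an \emph{atom} if $f=x^b$. It has one place at infinity if $b$ is odd and two if $b$ is even. We say that it is \emph{attached} at the centres of these places on $C$.

A \emph{chain} of length $l$ consists of disjoint small pieces $H_1,\dots,H_l$ of even size and non-separating odd singularities $s_0,\dots,s_l$, with $H_i$ attached at $s_{i-1}$ and $s_i$. The $s_i$ are distinct, except that $s_0=s_l$ is allowed for $l\geq2$. In that case the chain is \emph{closed}.
\end{definition}

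\begin{definition}\label{def:adm}
An $A_r$-stable curve $C$ is \emph{admissible} if the following hold.
\begin{itemize}
\item[(t)] No small piece of odd size is attached at a marking or at an odd singularity.
\item[(c)] There is no chain in which each of $s_0$ and $s_l$ is of type $A_1$ or $A_r$.
\item[(e)] If $n=0$, there is no $A_h$-singularity $q$ with $h>g$ such that $C\setminus q\simeq\{y^2=f(x)\}$ for a monic $f$ of degree $2g+1-h\geq0$.
\end{itemize}
The stack $\cU$ parametrizes admissible curves, except that $\cU_{1,1}^r=\cU_{1,1}^2=\cM_{1,1}^r$ for $r\geq2$.
\end{definition}

These are the conditions $(t_r)$, $(c_r)+(d_r)$ and $(e_r)$ of \cite[Definition~3.4]{GMP2}, written for double covers of $\bP^1$ only. The original conditions also involve double covers of trees of lines.

\begin{lemma}
The two definitions give the same curves.
\end{lemma}

\begin{proof}
Suppose that a hyperelliptic curve $(\Gamma,\sigma)$ of positive genus occurs in a violation of the original conditions, and that $\Gamma/\sigma$ is reducible. If $\Gamma$ has $a\in\{1,2\}$ attaching points, then $2g(\Gamma)+a\leq r$. Let $\Gamma'$ be the preimage of a leaf of $\Gamma/\sigma$ that avoids the image of these points. It meets the rest of $\Gamma$ in a node, a tacnode or two nodes \cite[Proposition~3.2]{Per}. By stability it is the closure of a piece.

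In the first two cases this piece violates (t). In the third case, if the rest of $\Gamma$ is connected, then $g(\Gamma')<g(\Gamma)$ and the piece violates (c). Otherwise $\sigma$ exchanges the two components of the rest. Then $a=2$ and each component contains an attaching point. The two nodes are therefore non-separating in $C$, and (c) fails again.
\end{proof}

\begin{remark}\label{rem:large-r}
We do not count a single piece with both ends at one node as a chain. This convention matters only for $n=0$ and $r\geq2g$, and there $\cU_g^r=\cU_g^{2g-1}$. Indeed, for $n=0$ the pieces in (t) and (c) have size at most $2g-1$, while (e) excludes $A_{2g}$, $A_{2g+1}$ and non-separating $A_{2g-1}$. So for $n=0$ we need the next theorem only when $r\leq2g-1$.
\end{remark}

\begin{theorem}[Gori--Modin--Pernice]\label{thm:GMP}
\leavevmode
\begin{enumerate}
\item The identity component of the automorphism group of an admissible curve is a torus \cite[Corollary~4.26]{GMP1}.
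\item The substack $\cU\subset\cM$ is open, and the embedding is $\textsf{S}$-complete \cite[Theorems~3.13 and~4.4]{GMP2}.
\item The stack $\cU$ is $\Theta$-complete \cite[Theorem~A]{GMP3}.
\item If $\cU$ has a separated good moduli space, then this space is proper \cite[Theorem~C]{GMP3}.
\end{enumerate}
\end{theorem}

\subsection{Linked families}

We have $\cM=[Y/\GL_N]$, where $Y$ is the smooth quasi-projective scheme of curves with a basis of sections of a fixed large power of the log-dualizing sheaf $\omega^{\log}$. Smooth curves are dense in $Y$.

For a dvr $R$ with uniformizer $\pi$, put $\ST_R=[\Spec(R[s,z]/(sz-\pi))/\Gm]$, where $s$ and $z$ have weights $1$ and $-1$. Let $\cV\subset\cM$ be open. Two $R$-points of $\cV$ with an identification of their generic fibres give a map $\ST_R\setminus0\to\cV$. We call them \emph{linked in $\cV$} if this map extends to $\ST_R$, and we call the fibre over $0$ the \emph{centre}. The extension is unique because $\cM$ has affine diagonal. Thus $\cV$ is $\textsf{S}$-complete exactly when all such pairs are linked.

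\begin{lemma}\label{lem:generic}
Being linked in $\cV$ is unaffected by extensions of dvrs. The stack $\cV$ is $\textsf{S}$-complete if all pairs with smooth generic fibre are linked, for $R=k[[\pi]]$ with $k$ algebraically closed.
\end{lemma}

\begin{proof}
Let $Y'\subset Y$ be the preimage of $\cV$, and embed $Y$ equivariantly in the projectivization of a representation. By the Cartan decomposition, the two points are represented by $y$ and $\lambda(\pi)y$ in $Y'(R)$, for a cocharacter $\lambda$. A vector bundle on $\ST_R$ is determined by its restriction to $\ST_R\setminus0$. So the points are linked if and only if $\lambda(s)y$ extends to a map $\Spec R[s,z]/(sz-\pi)\to Y'$.

Write $y=[\sum y_i]$, where $y_i$ has weight $i$ and valuation $v_i$. The components of $\lambda(s)y$ are $s^{v_i+i}z^{v_i}$ times primitive vectors. Hence the map extends if and only if one index $i$ minimizes both $v_i$ and $v_i+i$, and the reduction of $[y_i]$ lies in $Y'$.

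This condition is invariant under extensions of dvrs. It also depends only on $y$ modulo a large power of $\pi$. Since $Y'$ is smooth, over $k[[\pi]]$ we can perturb $y$ to arbitrarily high order so that its generic fibre is a smooth curve.
\end{proof}

From now on $R=k[[\pi]]$ with $k$ algebraically closed, and we adjoin roots of $\pi$ whenever convenient. We use the following lifting property. The stacks $\Spec R$, $\Theta_k$ and $\ST_R$ are coherently complete along their closed points. So a map from one of them lifts uniquely along an affine \'etale morphism, once a lift is given on the residual gerbe of the closed point; see \cite{AHR}.

\begin{lemma}\label{lem:transitive}
Being linked in $\cU$ is transitive.
\end{lemma}

\begin{proof}
Suppose that $\cC_1$ and $\cC_3$ are linked to $\cC_2$. Choose a closed point $x$ of $\cU_k$ in the closure of the special fibre $C_2$ of $\cC_2$. There is an affine \'etale neighbourhood $\cW=[\Spec A/\Aut(x)]\to\cU_k$ of $x$ \cite{AHR}. Since $\cU$ is $\Theta$-complete, it can be taken $\Theta$-surjective \cite[Section~4]{AHLH}. This means that every lift of the open point of a map $\Theta_k\to\cU_k$ extends to a lift of the map.

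Lift $\cC_2$ to $\cW$. Each of the two families over $\ST_R$ contains a copy of $\Theta_k$ that joins $C_2$ to the centre. This copy lifts, and hence so does the whole family, compatibly with the lift of $\cC_2$. Thus $\cC_1$ and $\cC_3$ lift to $R$-points of $\cW$ with the same generic point. They are linked because $\cW$ is $\textsf{S}$-complete.
\end{proof}

\subsection{Removing separating singularities}\label{sub:sprout}

Let $q\in C$ be an $A_{b-1}$-singularity with $b\geq4$ even. Normalize $C$ at $q$, attach an atom of size $b$ by nodes at the two new points, and contract the unstable rational components. We denote the result by $C^q$.

This operation comes from the usual weighted blowup; see \cite{Fed}. A deformation $\cC$ of $C$ over $R$ has a local equation
\[
y^2=x^b+a_2x^{b-2}+\dots+a_b
\]
at $q$. Suppose that the $a_j$ are not all zero. We may assume that $e=\min_j\val(a_j)/j$ is an integer, and we put $\alpha_j=a_j/\pi^{ej}$. Pull $\cC$ back to $R[s,z]/(sz-\pi)$ and blow up $(x,y,s^e)$ with weights $(1,b/2,1)$. The two charts are
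\[
y'^2=x'^b+\sum_j\alpha_jz^{ej}x'^{b-j}
\qquad\text{and}\qquad
xw=s^e,\quad y''^2=1+\sum_j\alpha_jz^{ej}w^j .
\]
The family is therefore flat, and over $s=0$ the point $q$ is replaced by a piece attached by two nodes. The unstable components are smooth rational curves that meet the rest in nodes, so they can be contracted as for nodal curves. This links $\cC$ in $\cM$ to a family $\cC'$, with centre $C^q$. In the special fibre of $\cC'$, the polynomial of the new piece has at least two distinct roots.

If all $a_j$ vanish, the same blowup over $R[s]$ with $e=1$ gives a map $\Theta_R\to\cM$. It performs the operation $C\mapsto C^q$ on both fibres of $\cC$.

We call a curve \emph{plain} if all its separating singularities are nodes.

\begin{lemma}\label{lem:plain}
If $C$ is admissible and $q$ is separating, then $C^q$ is admissible. Consequently, every generically smooth $R$-point of $\cU$ is linked in $\cU$ to one with plain special fibre. If $n=0$ and the original special fibre is not plain, the new one has a separating node.
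\end{lemma}

\begin{proof}
A piece of odd size is irreducible of positive genus. The singularities and attaching points of a piece in a chain are non-separating. So no piece occurring in (t) or (c) for $C^q$ meets the new atom, and a violation in $C^q$ gives one in $C$. If $C^q$ violates (e), all its components pass through one point. Then $C^q$ is the atom, so $C$ consists of two lines glued at $q$ and violates (e).

As $\cU$ is open, the link from $\cC$ to $\cC'$ lies in $\cU$. The new piece of $\cC'$ contains no separating singularity, because its polynomial has two distinct roots. If $n=0$, it is attached at a separating node. We conclude by induction on the number of separating singularities that are not nodes, using Lemma~\ref{lem:transitive}.
\end{proof}

\section{Good moduli properties of \texorpdfstring{$\cU_{g,n}^r$}{U}}\label{sec:gms}

\begin{theorem}\label{thm:gms}
The stack $\cU$ is $\textsf{S}$-complete and has a proper good moduli space.
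\end{theorem}

\begin{proof}
Take two $R$-points of $\cU$ with the same smooth generic fibre. By Lemma~\ref{lem:generic}, $\textsf{S}$-completeness follows if we link them in $\cU$. By Lemmas~\ref{lem:transitive} and~\ref{lem:plain}, we may assume that their special fibres are plain. Propositions~\ref{prop:classify} and~\ref{prop:link} below then link them in $\cM$, and the centre is admissible by Theorem~\ref{thm:GMP}(2). The second assertion follows from Theorem~\ref{thm:GMP}(3),(4) and \cite[Theorem~A]{AHLH}.
\end{proof}

In the rest of the section, $X$ is a smooth $n$-pointed curve over $k((\pi))$. We extend scalars to the Hahn series field $K=k((\pi^{\bR}))$, with valuation ring $K^\circ$. This field is complete and algebraically closed, with value group $\bR$.

\subsection{Formal fibres of \texorpdfstring{$A$}{A}-singularities}

We recall some standard facts about $\Xan$; see \cite{BL,BPR}. A \emph{model} is a flat projective model of $X$ over $K^\circ$ with reduced special fibre. Each component of the special fibre gives a type $2$ point of $\Xan$, called a \emph{vertex} of the model. Models correspond in this way to nonempty finite sets of type $2$ points. The components of the complement of the vertex set are the formal fibres of the closed points. Discs correspond to smooth points and annuli to nodes. We also use the following fact.

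\begin{itemize}
\item[$(\star)$] Let $A\subset\Xan$ be an affinoid domain. If the vertices of a model that lie in $A$ are exactly the boundary points of $A$, then $A$ is the preimage of an open subset of the special fibre. This subset is isomorphic to the canonical reduction of $A$.
\end{itemize}

The vertices of the Deligne--Mumford stable model are called \emph{essential}. They are the points that have positive genus, or at least three directions not leading into an unmarked open disc. Let $G\subset\Xan$ be the stable skeleton. It is a metric graph whose vertices are the essential points and the markings. An edge $e$ has length $\ell(e)$, which is infinite if $e$ ends at a marking. Let $\tau\colon\Xan\to G$ be the retraction.

\begin{definition}
A \emph{cell} of size $b\geq1$ is an open subset $W\subset\Xan$ isomorphic to $\{y^2=f(x),\ |x|<1\}$, where $f$ is monic of degree $b$ and has distinct roots, all in $\{|x|<1\}$.
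\end{definition}

The formal fibre of an $A_{b-1}$-singularity is a cell of size $b$, by the form of its versal deformation. Cells of sizes $1$ and $2$ are discs and annuli.

Let $B\subset\{|x|<1\}$ be a closed disc containing $c$ roots of $f$. The other linear factors of $f$ are squares of units on $B$. After rescaling, $x^{-1}(B)$ is therefore $\{y^2=f_B(x),\ |x|\leq1\}$ with $f_B$ monic of degree $c$. Its canonical reduction is $y^2=\bar f_B(x)$.

Suppose that $b\geq3$, and let $B$ be the smallest closed disc containing all the roots. We call $x^{-1}(B)$ the \emph{core} of $W$, and its boundary the \emph{top}. The rest of $W$ consists of the \emph{legs}: one annulus if $b$ is odd, and two annuli of equal length if $b$ is even. The components of the core minus the top are the \emph{children} of $W$. They are cells of size less than $b$, because $\bar f_B$ has at least two distinct roots.

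The top is one point unless $\bar f_B$ is a square. In that case it has two points, each carries one leg, and each root of $\bar f_B$ gives a child that joins them.

\begin{definition}
A cell $W$ is \emph{good} if $3\leq b\leq r+1$, it contains no marking, and $\Xan\setminus W$ is connected and contains a vertex of $G$. The set $S$ of vertices of $G$ in a good cell is called a \emph{block}. We write $S^c$ for the set of the remaining vertices.
\end{definition}

\begin{lemma}\label{lem:cell}
Let $W$ be a good cell of size $b$ with block $S$.
\begin{enumerate}
\item The top lies in $S$. The sets $S$ and $S^c$ span connected subgraphs. They are joined by one edge for each leg, and the leg is the preimage under $\tau$ of an initial segment of that edge.
\item We have $b-2=\sum_{v\in S}(2g(v)-2+\deg v)$.
\item The children of size at least $3$ are good, and $S$ is the disjoint union of their blocks and the top.
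\item If the top has two points, they are joined by three edge-disjoint paths in $G$.
\end{enumerate}
\end{lemma}

\begin{proof}
The polynomial $\bar f_B$ of the core has degree at least $3$ and at least two distinct roots. So each rational component of the complete normalization of $y^2=\bar f_B$ has at least three points over the singularities or over infinity. These points are the directions into the legs and into the children of size at least $2$.

None of these directions leads into an unmarked disc. A child of odd size at least $3$ has positive genus, a child of even size lies on a loop through the top, and a leg leads to a vertex of $G$. Hence the top is essential, and each leg starts along an edge of $G$.

If a leg turned away from its edge, its far end would bound an unmarked closed disc, which would be a component of $\Xan\setminus W$. If that edge returned to $S$, then $\Xan\setminus W$ would lie over the interior of the edge. Neither is possible for a good cell. Since $W$ and its complement are connected, (1) follows.

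Both sides of (2) equal $2g(W)-2$ plus the number of legs. Part (3) follows from the description of the core. In (4), two paths run through children and the third runs through $S^c$.
\end{proof}

Thus the size $b(S)$, the core, the top and the children depend only on $S$. Let $W_S(t)$ and $A_S(t)$ be the preimages under $\tau$ of the open and closed $t$-neighbourhoods of the subgraph spanned by $S$. Every good cell has the form $W_S(t)$, and its core is $A_S(0)$. Put
\[
\rho_S=\sup\{t : W_S(t)\text{ is a good cell with block }S\}\in(0,\infty].
\]
For $0\leq t<\rho_S$, the affinoid $A_S(t)$ is the preimage of a closed disc containing all the roots. Its canonical reduction is $y^2=\bar f(x)$ with $\deg\bar f=b(S)$, and it is an atom if $t>0$.

\subsection{Nesting of blocks}

We call a block $S$ \emph{full} if the component of $\Xan\setminus S^c$ containing it is a cell. The block of a child is full. We call $S$ \emph{dominated} if $n=0$, $b(S)>g+1$, and $S^c$ is a full block. In that case $b(S)+b(S^c)=2g+2$ by Lemma~\ref{lem:cell}(2).

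\begin{lemma}\label{lem:nest}
Let $S$ be a block.
\begin{enumerate}
\item Let $\emptyset\neq T\subsetneq S$, and suppose that $T$ and $T^c$ span connected subgraphs joined by at most two edges. Then $T$ lies in a child of $S$ and is a full block.
\item If $T$ is a block and neither $S$ nor $T$ is dominated, then $S$ and $T$ are nested or disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $T$ meets the top of $S$, it contains the whole top by Lemma~\ref{lem:cell}(4). Then no edge joins $S\setminus T$ to $S^c$, although $T^c$ is connected. So $T$ avoids the top. Being connected, it lies in the block of a child. Either it equals that block, or we continue by induction on the size.

(2) Suppose that $S\cap T$, $S\setminus T$ and $T\setminus S$ are nonempty. Assume first that some vertex lies outside $S\cup T$. Since $T$ and $T^c$ are connected, one edge leaves $S$ from $S\cap T$ and another leaves it from $S\setminus T$. So $T$ separates the two points of the top of $S$, contrary to Lemma~\ref{lem:cell}(4).

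Hence $S\cup T$ contains all vertices, and $n=0$. By (1), both $S^c\subsetneq T$ and $T^c\subsetneq S$ are full blocks. Lemma~\ref{lem:cell}(2) gives $b(S)+b(T)>2g+2$, so $S$ or $T$ is dominated.
\end{proof}

\subsection{The polyhedron of models}

Let $S_1,\dots,S_m$ be the maximal elements among the blocks that are not dominated. They are disjoint by Lemma~\ref{lem:nest}. Define $P\subset\bR^m$ by
\[
0\leq t_i\leq\rho_{S_i},\qquad t_i+t_j\leq\ell(e)\quad\text{for each edge $e$ between $S_i$ and $S_j$, $i\neq j$}.
\]
This is a convex polyhedron with nonempty interior $P^\circ$. For $t\in P$, let $\cC_t$ be the model with the following vertices:
\begin{itemize}
\item the essential points outside $S_1\cup\dots\cup S_m$;
\item for each $i$, the points at distance $t_i$ from $S_i$ on the edges leaving $S_i$.
\end{itemize}

\begin{proposition}\label{prop:classify}
Let $\cC$ be a model defined over $R$ whose special fibre $C$ is plain and admissible. Then $\cC=\cC_t$ for a rational point $t\in P$.
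\end{proposition}

\begin{proof}
Let $q\in C$ be a singularity that is not a node. Its formal fibre has connected complement, because $C$ is plain. Suppose that this complement contains no vertex of $G$. Then $n=0$ and the normalization of $C$ at $q$ has genus $0$. By stability it is a line, or two lines each through a branch of $q$, so $C$ violates (e).

The formal fibres of these singularities are therefore disjoint good cells $W_{T_j}(d_j)$, with $d_j>0$ rational. The vertices of $\cC$ are the boundary points of these cells and the essential points outside them. Indeed, the other formal fibres contain no essential point. Any further vertices would give a nodal subcurve of genus $0$ with at most two attaching nodes and markings in total, contrary to stability.

\emph{Claim.} Let $S$ be a block that properly contains every $T_j$ that it meets. Then the vertices of $\cC$ in the core of $S$ are exactly the points of the top.

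We argue by induction on $b(S)$. By Lemma~\ref{lem:nest}(1), each $T_j\subset S$ lies in a child. So the top consists of vertices of $\cC$, and the children of size at most $2$ contain none. Suppose that a child $W_{S'}(\ell)$ of size at least $3$ contains a vertex. If $S'=T_j$ for some $j$, put $d=d_j<\ell$. Otherwise put $d=0$ and apply the induction hypothesis to $S'$.

In both cases the vertices in this child are the boundary points of $A_{S'}(d)$. By $(\star)$, this affinoid reduces to a piece of $C$. The piece is small because $b(S')<b(S)\leq r+1$. It is attached at the nodes whose formal fibres are the annuli of $W_{S'}(\ell)\setminus A_{S'}(d)$. If there are two nodes, they are distinct and non-separating. This violates (t) or (c), and the claim follows.

Next suppose that some $T_j$, say $T_1$, is dominated. Put $S=T_1^c$, and let $\ell$ be the common length of the edges leaving $S$. Then $W_S(\ell)$ is a cell, and all other $T_j$ lie in $S$. Put $d=d_j$ if $S=T_j$, and $d=0$ otherwise. We have $d\leq\ell-d_1<\ell$. By $(\star)$, together with the claim when $d=0$, the affinoid $A_S(d)$ reduces to a piece. It is small because $b(S)<g+1<b(T_1)$. If $d+d_1<\ell$, this piece is attached at nodes and violates (t) or (c). If $d+d_1=\ell$, it is the complement of the $A_{b(T_1)-1}$-singularity and violates (e).

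So no $T_j$ is dominated, and each lies in some $S_i$. Put $t_i=d_j$ if $S_i=T_j$, and $t_i=0$ otherwise. Then $t\in P$ because the cells are disjoint. Applying the claim to the $S_i$ with $t_i=0$, we see that $\cC$ and $\cC_t$ have the same vertices.
\end{proof}

\begin{proposition}\label{prop:link}
For rational points $t,t'\in P$, the models $\cC_t$ and $\cC_{t'}$ are defined over a finite extension of $R$ and are linked in $\cM$. If $t\neq t'$, the centre is the special fibre at every interior point of the segment $[t,t']$.
\end{proposition}

\begin{proof}
For $t\in P^\circ$, the special fibre of $\cC_t$ is obtained from the stable reduction of $X$ by replacing the subcurve of each $S_i$ with an atom of size $b(S_i)$. This follows from $(\star)$. The result is an $A_r$-stable curve $C_*$ independent of $t$, and $\mathbf T=\Aut(C_*)^\circ\simeq\Gm^m$ has one factor for each atom. Fix a rational point $t^0\in P^\circ$. Its vertices are rational points of $G$, so we may assume that $\cC_{t^0}$ is defined over $R$.

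\emph{Step 1: a torus orbit of models.} Choose $y_0\in Y(k)$ over $C_*$ such that $\mathbf T\subset\GL_N$ is diagonal. Choose a $\mathbf T$-invariant affine slice $Z\subset Y_k$ through $y_0$, transverse to the orbit of $y_0$. Embed $Z$ equivariantly as a closed subscheme of an affine space with weights $w_a$, with $y_0$ at the origin. By Hensel's lemma, $\cC_{t^0}$ is given by a point $\xi\in Z(R)$ that reduces to $y_0$.

For $u\in\bR^m$ we have an element $\pi^u\in\mathbf T(K)$. The point $\pi^u\xi$ is integral exactly when $u$ lies in
\[
Q=\{u:\val(\xi_a)+\langle w_a,u\rangle\geq0\text{ for all }a\}.
\]
It then defines an $A_r$-stable model $\cD_u$ of $X$. Let $Q^\circ\ni0$ be the open set where all these inequalities are strict. For $u\in Q^\circ$, the reduction of $\pi^u\xi$ is $y_0$. For $u\in Q\setminus Q^\circ$, it is a different point whose $\mathbf T$-orbit has $y_0$ in its closure. Since $y_0$ is isolated in $Z\cap\GL_N y_0$, the special fibre of $\cD_u$ is isomorphic to $C_*$ if and only if $u\in Q^\circ$.

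We will show that
\begin{equation}\label{eq:identify}
t-t^0\in Q\quad\text{and}\quad\cC_t=\cD_{t-t^0}\qquad\text{for all }t\in P.
\end{equation}

\emph{Step 2: local motion of the vertices.} Suppose that $u\in Q^\circ$, $t\in P^\circ$ and $\cD_u=\cC_t$. Let $(\sigma_j)$ be the basis of sections given by $\pi^u\xi$. Then $\cD_{u+\delta}$ is embedded by the sections $\pi^{\chi_j(\delta)}\sigma_j$, for characters $\chi_j$ of $\mathbf T$. A point of $\Xan$ is a vertex of this model when the reduction of its image in projective space is not a closed point.

Let $\Gamma$ be a component of $C_*$ with vertex $v$, and let $J$ index the sections that do not vanish on $\Gamma$. For small $\delta$, the other sections have strictly smaller absolute value near $v$ and can be ignored. If $\mathbf T$ acts trivially on $\Gamma$, the $\chi_j$ with $j\in J$ coincide. Then $v$ remains a vertex.

Suppose that $\Gamma$ belongs to the $i$-th atom. Let $\zeta$ be a coordinate on its normalization, with its zero at the singularity and its pole at the attaching point. For $j,j'\in J$, the ratio $\sigma_j/\sigma_{j'}$ restricts to a multiple of some $\zeta^d$, and $d$ is not always zero. We normalize the identification $\mathbf T\simeq\Gm^m$ so that $\chi_j(\delta)-\chi_{j'}(\delta)=d\delta_i$.

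Let $v(\epsilon)$ be the point at signed distance $\epsilon$ from $v$ on its edge, measured away from the block. By the slope formula \cite{BPR}, the ratio $\sigma_j/\sigma_{j'}$ has valuation $-d\epsilon$ there, for small $\epsilon$. So the rescaled ratios all have valuation $0$ at $v(\delta_i)$. One of them has nonzero slope, and hence nonconstant reduction. Thus $v(\delta_i)$ is a vertex of $\cD_{u+\delta}$.

We have found as many vertices as $C_*$ has components. Therefore $\cD_{u+\delta}=\cC_{t+\varpi\delta}$ for small $\delta$, where $\varpi$ is the permutation that matches the atoms of $y_0$ with the blocks. We number the atoms so that $\varpi$ is the identity at $u=0$.

\emph{Step 3: continuation.} Let $\Omega$ be the interior of the set of $t\in P^\circ$ that satisfy \eqref{eq:identify}. It contains $t^0$ by Step~2.

Consider the measure $\sum_\Gamma\deg(\omega^{\log}|_\Gamma)[v_\Gamma]$ on the vertices of $\cD_u$. Up to a fixed factor, it is the curvature of the metric defined by the rescaled basis. This metric is continuous in $u\in Q$ for the uniform topology, so the measure is weakly continuous \cite{CL}. The vertices of $\cC_t$ are continuous in $t\in P$, and they have constant positive masses on $P^\circ$. As $Q$ is closed, \eqref{eq:identify} holds on the closure $\overline\Omega$.

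If $t\in\overline\Omega\cap P^\circ$, the special fibre is $C_*$, so $t-t^0\in Q^\circ$ and Step~2 applies. The permutation $\varpi$ fixes a nonempty open set of vectors $\delta$, because $t\in\overline\Omega$. So it is the identity, and $t\in\Omega$. Since $P^\circ$ is connected, $\Omega=P^\circ$. This proves \eqref{eq:identify}.

Finally, let $t,t'\in P$ be rational. After adjoining a root of $\pi$, the two models are given by points $y$ and $\lambda(\pi)y$ of $Z(R)$, with $\lambda$ a cocharacter of $\mathbf T$. Each nonzero coordinate of $\lambda(s)y$ is a unit times $s^{v'}z^{v}$, where $v,v'\geq0$ are its valuations at the two points. Hence $\lambda(s)y$ extends over $\Spec R[s,z]/(sz-\pi)$. Its value at the origin is the reduction of $\lambda(\pi^\epsilon)y$ for every $0<\epsilon<1$.
\end{proof}

\section{Maximality of the stack of admissible curves}\label{sec:max}

We call $(g,n,r)$ \emph{exceptional} if it is listed in part (2) of the Main Theorem.

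\begin{theorem}\label{thm:max}
There is an open substack $\cU\subsetneq\cV\subset\cM$ with a separated good moduli space if and only if $(g,n,r)$ is exceptional.
\end{theorem}

\begin{proof}
If $r\leq2$, $g=0$ or $(g,n)=(1,1)$, then $\cU=\cM$. In the other non-exceptional cases, let $\cV\supset\cU$ be open with a separated good moduli space. Its curves satisfy (e) by \cite[Lemma~3.15]{GMP2}, which has no hypothesis on $r$. They satisfy (c) and (t) by Lemmas~\ref{lem:chains} and~\ref{lem:tails}. So $\cV=\cU$.

Now let $n=0$, $g\in\{2,3\}$ and $r>g$. A curve with an $A_h$-singularity, $h>g$, deforms to a curve whose only singularity is an $A_{g+1}$. That curve is irreducible of geometric genus $g-2$, so it violates (e). It follows that $\cU_g^r\subset\cU_g^g$. The inclusion is strict, as two smooth curves of genus one meeting in $g-1$ nodes show, and $\cU_g^g$ has a proper good moduli space. The case $g\geq5$ is Proposition~\ref{prop:larger}.
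\end{proof}

\subsection{Basins of attraction}

We recall the equivariant deformation theory of \cite[Section~4.3]{GMP1}; see also \cite[Section~2.4]{GMP2}. A \emph{rosary} $(A_{h_1},\dots,A_{h_m})$, with odd $h_i\geq3$, is a string of $m+1$ lines glued $\Gm$-equivariantly in these singularities. The tangent weights alternate in sign along it.

Let $C_0$ be glued by nodes from rosaries, atoms and smooth curves, and fix a cocharacter of $\Aut(C_0)$. The positive and negative weight spaces of $\Def(C_0)$ parametrize the two \emph{basins}. At a singularity $q$, all weights of $T^1_q$ have the sign of the sum of the tangent weights of the branches. We call this the sign of $q$. The crimping space of $q$ has the opposite sign.

In the general curve of the positive basin, the negative singularities persist with general crimping, and the positive ones are smoothed. The atom around a positive singularity becomes a general piece of the same size. The negative basin is described symmetrically.

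Below, \emph{general} refers to the geometric generic point. If the smooth parts of $C_0$ are general, the general curve of a basin is general among all curves with the same arrangement of singularities and pieces. Indeed, that locus is irreducible, and the codimensions agree. The crimping space of an atom of size $b$ has dimension $\lfloor(b-3)/2\rfloor$, which is also the number of conditions for a one- or two-pointed curve to be a piece of size $b$.

\begin{lemma}\label{lem:tests}
Let $\cV\subset\cM$ be open with a separated good moduli space.
\begin{enumerate}
\item If $\cV$ meets both basins of $C_0$, then $C_0\in\cV$.
\item Suppose that $C_0\in\cV$ and that $C$ lies in its positive basin. A singularity of $C$ that comes from a negative singularity of $C_0$ keeps its type under every specialization of $C$ in $\cV$. The same holds with the signs reversed.
\item Let $q$ be an odd singularity of $C\in\cV$ that is not a node, and let $C'$ be the general deformation of $C$ that preserves $q$. If $(C')^q\in\cV$, then $C^q\in\cV$.
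\end{enumerate}
\end{lemma}

\begin{proof}
Points of the two basins define a family over $\ST_R$ with centre $C_0$, as in the proof of \cite[Proposition~2.12]{GMP1}. So (1) follows from $\textsf{S}$-completeness. Part (3) follows from $\Theta$-completeness and the family over $\Theta_R$ of Section~\ref{sub:sprout}.

In (2), the degeneration and the specialization extend to a family over $\Theta_R$. Let $q$ be the negative singularity, and let $q_0$ be its limit in the closed fibre. The weights of $T^1_q$ occur in $T^1_{q_0}$, so all weights of $T^1_{q_0}$ are negative. The equivariant classifying map from the family to $T^1_{q_0}$ therefore vanishes. Thus the family is equisingular at $q_0$.
\end{proof}

\subsection{The non-exceptional cases}

In this subsection $\cV\supset\cU$ is open with a separated good moduli space, and $(g,n,r)$ is not exceptional. We also assume $r\geq3$, $g\geq1$ and $(g,n)\neq(1,1)$. So if $n=0$, then $g\geq4$ or $g=r=3$. Recall that the curves of $\cV$ satisfy (e).

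The general curve with one non-separating $A_h$-singularity, $2\leq h\leq r$, is irreducible and satisfies (t) and (c). It violates (e) exactly when $n=0$, $h>g$ and its geometric genus is at most $1$.

\begin{lemma}\label{lem:nodal}
No curve of $\cV$ has a small piece of odd size attached at a node or a marking. None has a small piece of even size attached at two distinct non-separating nodes.
\end{lemma}

\begin{proof}
Otherwise $\cV$ contains the general such curve $H\cup C_1$. Here $H$ is the piece, of size $b$, and $C_1$ is smooth or empty. If $n=0$ and $g(C_1)=1$, then $C_1$ is itself such a piece, and we start again with it in place of $H$. So we may assume that $n>0$ or $g(C_1)\geq2$.

Replace $H$ by an atom to obtain $C_0$. One basin contains $H\cup C_1$. The other contains the general curve $C'$ with a non-separating $A_{b-1}$, which is admissible. By Lemma~\ref{lem:tests}(1),(2), this singularity cannot become an $A_b$ under a specialization in $\cV$. But $C'$ specializes in that way to the following admissible curve:
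\begin{itemize}
\item for $b$ even, the general curve with an $A_b$;
\item for $b\geq5$ odd, the general curve in which an unmarked line is attached by a separating $A_b$;
\item for $b=3$ and $g\geq2$, the general curve with a non-separating tacnode;
\item for $b=3$ and $g=1$, two marked lines glued in a tacnode.\qedhere
\end{itemize}
\end{proof}

\begin{lemma}\label{lem:chains}
Every curve of $\cV$ satisfies \textup{(c)}.
\end{lemma}

\begin{proof}
Choose a violating chain in a curve $C\in\cV$, with length $l$ as small as possible. Then $r\geq4$, and none of $s_1,\dots,s_{l-1}$ is of type $A_1$ or $A_r$.

Suppose that an end $q$ of the chain is an $A_r$. The general curve $C'$ with a non-separating $A_r$ lies in $\cV$, so it satisfies (e). Hence it is marked or has geometric genus at least $2$, since otherwise $r\geq2g-3>g$. So $(C')^q$ is admissible, and $C^q\in\cV$ by Lemma~\ref{lem:tests}(3). We may therefore assume that both ends are nodes. Lemma~\ref{lem:nodal} gives $l\geq2$.

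We may take $C$ general, and number the sizes $b_i$ of the pieces so that $b_1\leq b_l$. Either the chain is closed, or the rest of $C$ is a general smooth curve $C_1$. By Lemma~\ref{lem:nodal}, $C_1$ is marked or has genus at least $2$.

Let $s_i$ be of type $A_{h_i}$. Form $C_0$ by replacing the chain with the two rosaries
\[
(A_{b_1-1},A_{h_1})\qquad\text{and}\qquad(A_{b_2-1},A_{h_2},\dots,A_{b_l-1}),
\]
joined in this order by a node $p$. Let $\Gm$ act with tangent weight $2$ at the first singularity of the first rosary, and $1$ at the first singularity of the second. Then $p$ and the $A_{b_i-1}$ are positive, while the $A_{h_i}$ and the outer nodes are negative. So $C$ is the general curve of the positive basin. The second rosary is a violating chain of length $l-1$, so $C_0\notin\cV$. By Lemma~\ref{lem:tests}(1), it remains to show that the general curve $C^-$ of the negative basin lies in $\cV$.

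The curve $C^-$ is a cycle of at least three smooth components, so it satisfies (t) and (e). Its only node is $p$, and it has no $A_r$. A violating chain would thus be closed and would involve every component. In particular it would involve the line $L$ through $p$ and the $A_{b_2-1}$. A piece that involves $L$ must consist of $L$ and a second unmarked line. The neighbours of $L$ have positive genus or markings, unless the original chain is closed and $l=2$. In that case a second line meets $L$ in the $A_{b_2-1}$. The crimping is general, so the two lines form a piece only if $b_2=4$.

Thus $C^-$ is admissible unless $C$ consists of two unmarked curves of genus one meeting in a node and in $s_1$. Then $n=0$, and $s_1$ is an $A_{2g-5}$ with $2g-5<r$. Since $(g,n,r)$ is not exceptional, $g=4$.

In this last case, let $C_\circ$ be the rosary $(A_3,A_3,A_3)$ with its ends glued in a node. One of its basins contains $C$. The other contains a cycle of three lines glued in three tacnodes, which is admissible. Hence $C_\circ\in\cV$. The curve $C^-$ is obtained from $C_\circ$ by smoothing an outer tacnode, so $C^-\in\cV$.
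\end{proof}

\begin{lemma}\label{lem:tails}
Every curve of $\cV$ satisfies \textup{(t)}.
\end{lemma}

\begin{proof}
Suppose that $C\in\cV$ violates (t). By Lemma~\ref{lem:nodal}, the piece is attached at a separating singularity $q$ of type $A_{2j+1}$ with $j\geq1$. Let $C'\in\cV$ be the general deformation that preserves $q$.

If neither component of $C'$ is an unmarked curve of genus one, then $C'$ is admissible. So is $(C')^q$, by Lemma~\ref{lem:plain}. Then $C^q\in\cV$ by Lemma~\ref{lem:tests}(3), contrary to Lemma~\ref{lem:nodal}.

Hence $C'=E\cup C_1$ with $E$ unmarked of genus one. The curve $C_1$ is not an unmarked line, since $C'$ would then deform to a curve with an $A_{2g-2}$ that violates (e). Deform $q$ into a node and an $A_{2j-1}$, and let $C''\in\cV$ be the general curve so obtained. If $r\geq4$, Lemma~\ref{lem:chains} applied to $C''$ shows that $j\geq2$, and that $C_1$ is marked or has genus at least $2$. If $r=3$, then $j=1$.

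Attach to a general curve with the genus and markings of $C_1$, by two nodes, the rosary $(A_3,A_{2j-1})$ if $j\geq2$, or the atom of size $4$ if $j=1$. The resulting curve $C_0$ is admissible. Indeed, for $j\geq2$ neither singularity of the rosary is an $A_r$, and for $r=3$ condition (c) is empty.

Choose the cocharacter so that the first tacnode is positive. The positive basin contains $C''$, and the node of $C''$ comes from a negative node. But this node specializes to $q$ in $C'$, contrary to Lemma~\ref{lem:tests}(2).
\end{proof}

\subsection{A larger stack for \texorpdfstring{$r\geq2g-4$}{r >= 2g-4}}

Let $n=0$, $g\geq5$ and $b=2g-4\leq r$. For $f=x^b+a_2x^{b-2}+\dots+a_b$, let $H_f$ be the curve $y^2=f(x)$ completed by two smooth points $\infty_\pm$. For a scalar $\nu$, let $L_\nu$ be the projective conic $z_+z_-=\nu$. Glue $\infty_\pm$ to the point $z_\pm=\infty$ in a tacnode, identifying $1/x$ and $1/z_\pm$ to first order. This gives an $A_r$-stable curve $C_{f,\nu}$ of genus $g$.

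The curve $C_\circ=C_{x^b,0}$ is the rosary $(A_3,A_{b-1},A_3)$ with its ends glued in a node. It violates (c).

The group $\mathbf G=\Gm\times\mu_2$ acts on this family. The first factor scales $x$ and $z_\pm$ equally. The second changes the sign of $y$ and exchanges $z_+$ with $z_-$.

Every isomorphism between two members of the family comes from a unique element of $\mathbf G$. Indeed, $L_\nu$ is the union of the components on which the dualizing sheaf has degree at most $2$. So an isomorphism preserves the two subcurves. On $H_f$ it has the form $(x,y)\mapsto(ax,\pm a^{b/2}y)$, because $f$ has no term of degree $b-1$. On $L_\nu$ it is then determined by its derivatives at the tacnodes.

\begin{lemma}\label{lem:stable}
Let $C=C_{f,\nu}$ with $(f,\nu)\neq(x^b,0)$. Then $C$ is admissible, and every smoothing $\cC$ of $C$ over $R$ is the only admissible model of its generic fibre. In particular, $C$ is a closed point of $\cU$ with finite stabilizer.
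\end{lemma}

\begin{proof}
The curve $C$ has no separating singularity, so it satisfies (t). A point that lies on every component is at worst a tacnode, so (e) holds. Since $C$ has no $A_r$, a violating chain would begin with a piece attached at a node. The closure of this piece is a proper subcurve, and it meets the rest of $C$ in exactly its two attaching points.

If $f=x^b$, then $C$ has no node. Otherwise $H_f$ is irreducible, or its two components meet in at least two points. So a subcurve that meets the rest in two points contains all components of $H_f$ or none. If one of the two points is a node, the subcurve is a line of $L_0$ or the union of such a line with $H_f$. Neither is the closure of a piece attached at these two points. Hence $C$ is admissible.

Now apply Section~\ref{sec:gms} to the generic fibre of $\cC$. The two gluing tacnodes give blocks $S_1$ and $S_3$ of size $4$. A rational function that lifts $x$ presents the preimage of $\{y^2=f(x)\}$ as a double cover of the closed unit disc. Since $x$ has simple poles at $\infty_\pm$, this extends to a double cover of a slightly larger open disc. We obtain a block $S_2$ of size $b$.

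These three blocks partition the vertices of $G$, and each pair is joined by one edge, of length $\ell_{ij}$. By Lemma~\ref{lem:nest}(1), no union of several of them is a block, as its top would lie in a smaller block. So they are not dominated, and by Lemma~\ref{lem:nest}(2) they are the blocks that define $P$. We have $\cC=\cC_t$, where $t_1,t_3>0$, $t_2<\rho_{S_2}$, and
\[
t_1+t_2=\ell_{12},\qquad t_2+t_3=\ell_{23},\qquad\text{and}\qquad t_2=0\ \text{ or }\ t_1+t_3=\ell_{13}.
\]

Suppose that $\cC_{t'}$ is admissible for a rational $t'\neq t$. By Proposition~\ref{prop:link} and Theorem~\ref{thm:gms}, we may take $t'$ arbitrarily close to $t$. If $t_2'=0$, then $t_2=0$, $t_1'\leq t_1$ and $t_3'\leq t_3$. One of these inequalities is strict. The corresponding tacnode then lies on an atom attached at two nodes, which violates (c).

If $t_2'>0$, the special fibre is a cycle of lines. Each of the three cells gives a singularity that lies on a small atom. There is also a node for each strict inequality $t_i'+t_j'<\ell_{ij}$, and the displayed conditions force at least one. The nodes cut the cycle into rosaries. One of these has one or three singularities, and it violates (c).

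By Proposition~\ref{prop:classify}, $\cC$ is therefore the only plain admissible model. Since $C$ has no separating node, Lemma~\ref{lem:plain} shows that there is no other admissible model. Any specialization of $C$ in $\cU_k$ is also the special fibre of a model of the same generic fibre, so $C$ is closed. Its stabilizer is finite by the description of the isomorphisms.
\end{proof}

\begin{proposition}\label{prop:larger}
There is an open substack $\cV\subset\cM$ that contains $\cU$ and $C_\circ$ and has a separated good moduli space.
\end{proposition}

\begin{proof}
We have $\Aut(C_\circ)=\mathbf G$. Choose signs so that the tacnodes are positive. There are no zero weights, so $\Def(C_\circ)=V^+\oplus V^-$. The space $V^-$ consists of the deformations of the node and of the $A_{b-1}$.

By \cite[Theorem~1.2]{AHR} there is an affine \'etale map $\varphi\colon\cW=[\Spec A/\mathbf G]\to\cM$ that is an isomorphism on the residual gerbe of $C_\circ$. Moreover, $\cW$ is the pullback of $[\Def(C_\circ)/\mathbf G]$ to an \'etale neighbourhood of the origin of its good moduli space. After shrinking, the fibre over the origin is the union of $\cW^\pm=[V^\pm/\mathbf G]$. Only the origin of $\cW$ has infinite stabilizer.

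The curves of $\varphi(\cW^+)$ are closed chains and violate (c). The family $C_{f,\nu}$ lifts to $\cW^-$, and the lift is an isomorphism because it is one on tangent spaces. So $\varphi$ is fully faithful on the geometric points of $\cE=[(V^-\setminus0)/\mathbf G]$.

Let $\cU^s\subset\cU$ be the locus of geometric points that are closed and have finite stabilizer. It is open, because $\cU$ has a good moduli space. By Lemma~\ref{lem:stable} it contains $\varphi(\cE)$. The map $\cW\setminus\cW^+\to\Spec A^{\mathbf G}$ is proper, with fibre $\cE$ over the origin. So we can shrink $\cW$ until $\varphi(\cW\setminus\cW^+)\subset\cU^s$. Put
\[
\cV=\cU\cup\varphi(\cW).
\]
Then $\cV\setminus\cU=\varphi(\cW^+)$. The curve $C_\circ$ is the only point of this set with infinite stabilizer, so it is closed in $\cV$.

\emph{$\textsf{S}$-completeness.} Let $\cC$ and $\cC'$ be $R$-points of $\cV$ with the same smooth generic fibre. By Theorem~\ref{thm:gms} we may assume that $\cC$ is not admissible. Lift it to $\cW$. The generic point of the lift lies outside $\cW^+$, so it also has a limit in $\cE$. The resulting model $\cC^-$ is the only admissible one, by Lemma~\ref{lem:stable}.

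If $\cC'$ is admissible, it equals $\cC^-$. Otherwise the same procedure applied to $\cC'$ gives a second lift of $\cC^-$ with special point in $\cE$. The two lifts agree, because $\varphi$ is \'etale and fully faithful on $\cE$. In both cases $\cC$ and $\cC'$ lift to $\cW$ with the same generic point, so they are linked. Now apply Lemma~\ref{lem:generic}.

\emph{$\Theta$-completeness.} This can be checked after extensions of dvrs \cite[Section~3]{AHLH}. Consider a map $\Theta_R\setminus0\to\cV$, given by a family $\cC$ over $R$ and an isotrivial degeneration of its generic fibre $X$ to $X_0$. We may assume that the cocharacter of $X_0$ is nontrivial, since otherwise the map factors through $\Spec R$.

If $X_0\in\cU$, then $X\in\cU\setminus\cU^s$. So $X$ lies outside the open set $\varphi(\cW)$, and so does the special fibre of $\cC$. The map then lands in $\cU$, and it extends.

Otherwise $X_0=C_\circ$, and the degeneration lifts to $\cW^+$ or $\cW^-$. The lift of $X$ extends to an $R$-point $\xi$ of $\cW$ whose special point is the origin. By $\textsf{S}$-completeness, $\varphi(\xi)$ is linked to $\cC$ in $\cV$. The centre is $C_\circ$, because $C_\circ$ is closed. So the family over $\ST_R$ lifts to $\cW$, and by uniqueness of lifts it extends $\xi$. Thus $\cC$ lifts compatibly with the degeneration. The whole map $\Theta_R\setminus0\to\cV$ therefore factors through $\cW$, which is $\Theta$-complete.

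The proposition now follows from \cite[Theorem~A]{AHLH}.
\end{proof}

\begin{remark}
The proof of \cite[Lemma~3.20]{GMP2} treats chains attached to a complementary subcurve. For closed chains, Proposition~\ref{prop:larger} gives an exception to that lemma and to the case $r=2g-4$ of \cite[Corollary~3.21]{GMP2}. The main theorem of \cite{GMP2} is unaffected.
\end{remark}

\end{document}
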